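\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\UR}{\textsc{ur}}
\newcommand{\Search}{\textsc{search}}
\newcommand{\KL}[2]{\mathrm{D}(#1\,\|\,#2)}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dt}{dt}

\title{Multi-Round Lower Bounds for Pseudodeterministic Search,\\
with Consequences for Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A randomized algorithm for a search problem is pseudodeterministic if, on
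each input, it usually returns the same solution. A basic test case is the
universal relation, in which Alice and Bob hold distinct $n$-bit strings
and must name a position where they differ. One message of $O(\log^2 n)$
bits is enough to find such a position, but $\Omega(n)$ bits are needed to
find it pseudodeterministically.

That lower bound does not survive a second message. We prove that every
$k$-round pseudodeterministic protocol needs messages of
$\Omega\big(k^{-1}(n/\log^2 n)^{1/(k+1)}\big)$ bits. Messages of
$O(n^{1/k}\log n)$ bits suffice.

It follows that pseudodeterministically finding a nonzero coordinate of a
turnstile stream in a constant number $p$ of passes takes space
$n^{\Theta(1/p)}$, and that polylogarithmic space takes
$\Theta(\log n/\log\log n)$ passes. This settles, up to the constant in the
exponent, the multi-pass question of Goldwasser, Grossman, Mohanty and
Woodruff for this problem.

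We also prove a lifting theorem for bounded-round pseudodeterministic
protocols. It establishes, for every constant number of rounds, a conjecture
of G\"o\"os et al.: some total, efficiently verifiable search problem is
exponentially easier for randomized protocols than for pseudodeterministic
ones.
\end{abstract}

\section{Introduction}

When a search problem has many solutions, two runs of a randomized algorithm
on the same input may return different ones. Gat and Goldwasser~\cite{GG11}
proposed asking for more: each input should have one \emph{canonical}
solution, which the algorithm returns with high probability. Such algorithms
are called \emph{pseudodeterministic}. The designer may choose the canonical
solutions freely, so a lower bound has to defeat every choice at once. This
paper proves such bounds for two-party protocols with a limited number of
rounds. Formal definitions appear in Section~\ref{sec:prelim}.

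\paragraph{The Problem.}
In the universal relation $\UR_n$~\cite{KRW95}, Alice has $x\in\zo^n$, Bob
has $y\in\zo^n$, and $x\ne y$. They must find an index $i$ with
$x_i\ne y_i$. A natural canonical choice is the first such index. With $k$
rounds it can be found by an $n^{1/k}$-ary search using fingerprints. We ask
whether some cleverer choice is much cheaper to compute.

\paragraph{Our Results.}
Our main theorem says that no choice saves much more than one round.

\begin{theorem}[Main Theorem, Informal]\label{thm:informal}
Every $k$-round pseudodeterministic protocol for $\UR_n$ has a message of
about $n^{1/(k+1)}/k$ bits or more. In particular, polylogarithmic
communication requires $\Omega(\log n/\log\log n)$ rounds, and this many
rounds suffice.
\end{theorem}

The proof adapts the round elimination argument that Brody and
Chakrabarti~\cite{BC09} gave for Gap-Hamming-Distance. They confine Alice to
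the largest class of inputs on which her first message is the same. The
message then need not be sent. The class is still large, so it retains enough
freedom (by Sauer's Lemma) to carry on with the next round.

Their argument begins by fixing the random coins. We cannot do this, because
pseudodeterminism is a statement about how \emph{different} coins relate to
one another. Nor can we make the message constant for all coins at once,
since it may be a random hash of the input. We therefore replace the largest
message class by the input distribution that minimizes the entropy of the
message plus a penalty for moving away from the current distribution. For a
deterministic first message, the largest class is such a minimizer. In
general, the minimizer is still spread over many inputs, and under any
further mild restriction of the input the \emph{distribution} of the message
hardly changes. Once every round has been treated in this way, the output
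distribution no longer responds to mild restrictions. But one mild
restriction makes some index the canonical answer, and another makes the
same index a wrong answer.

Besides the main theorem, we derive multi-pass streaming bounds
(Corollary~\ref{cor:stream}) and a lifting theorem for total search problems
(Theorem~\ref{thm:lift}).

\paragraph{Motivation and Relation to Prior Work.}
Finding a nonzero coordinate of a vector under additive updates is the search
task behind $\ell_0$-sampling. It has a one-pass randomized algorithm using
$O(\log^2 n)$ space, and $\UR_n$ has a one-way protocol of the same
cost~\cite{JST11}. Goldwasser, Grossman, Mohanty and Woodruff~\cite{GGMW20}
showed that one-pass pseudodeterministic algorithms need $\Omega(n)$ space,
and raised the question of lower bounds for several passes. The recent linear
lower bound for pseudodeterministic frequency moments~\cite{FM26} also works
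with one-way communication. To our knowledge, no lower bound beyond those for
ordinary randomized algorithms was known for finding a nonzero coordinate in
two passes, or for $\UR_n$ in two rounds.

A second motivation is structural. Goldwasser, Impagliazzo, Pitassi and
Santhanam~\cite{GIPS21} separated randomized from pseudodeterministic
\emph{query} complexity using a total search problem whose solutions are easy
to check. In communication, such problems form the class $\mathsf{TFNP}$:
every input has a solution, and a solution can be verified deterministically
with polylogarithmic communication. G\"o\"os, Harms, Riazanov, Sofronova,
Sokolov and Yuan~\cite{GHR25} single out the following as the main
qualitative problem left open by their work.

\begin{conjecture}[\cite{GHR25}]\label{conj:tfnp}
Some $\mathsf{TFNP}$ communication problem has polylogarithmic randomized
complexity and pseudodeterministic complexity $n^{\Omega(1)}$.
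\end{conjecture}

We prove this for protocols with any constant number of rounds, using a
problem that has a one-round randomized protocol of cost $O(\log n)$. We do
not prove it for an unrestricted number of rounds.

\paragraph{Finer Points.}
The one-way bound of~\cite{GGMW20} has Bob reuse Alice's message on many
inputs of his own. He finds the canonical index, corrects it, and repeats
until he has learned most of her input. With a second round, each new input
calls for a new conversation, and the argument stops working. Methods that
ignore the number of rounds cannot give a polynomial bound either, because
binary search solves $\UR_n$ pseudodeterministically with $O(\log^2 n)$ bits.
Finally, the usual round elimination lemmas~\cite{MNSW98} apply to all
randomized protocols, for which $\UR_n$ is easy.

\paragraph{Connections to Recent Work.}
For partial Boolean functions, pseudodeterministic lower bounds are known
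without any limit on rounds. Following Gavinsky's result for parity decision
trees~\cite{Gav25}, the paper~\cite{GHR25} gives a separation of $O(\log n)$
from $\Omega(\sqrt n)$, and Watson~\cite{Wat26} gives one in which the
randomized protocol has zero-sided error. Those functions have inputs outside
the promise, on which every answer is allowed and none need have a
certificate. They are not $\mathsf{TFNP}$ problems.

We borrow from~\cite{Gav25,GHR25} the device of fixing the coins once to find
a large set on which the canonical answer is nearly constant. The conclusion
of our round elimination lemma is a strong data processing inequality in the
sense of Ahlswede and G\'acs~\cite{AG76}. Its proof uses the Gibbs form of a
minimizer, as in Blahut's algorithm~\cite{Bla72}, and its purpose resembles
that of conditioning to reduce correlations~\cite{RT12}.
Section~\ref{sec:tfnp} uses blockwise density and a uniformity lemma from the
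lifting literature~\cite{GLM16,GPW17}.

\section{Basic Definitions, Notation and Preliminaries}\label{sec:prelim}

All sets are finite and all logarithms are to base $2$. A \emph{search
problem} assigns to each input pair $(x,y)$ a set of \emph{solutions},
contained in an output set $\cO$ with $|\cO|\ge2$. An input is \emph{valid}
if it has a solution. We write $\ell=\log|\cO|$. For $\UR_n$ we have
$\cO=[n]$, and the valid inputs are those with $x\ne y$.

\paragraph{Protocols.}
A \emph{$k$-round protocol with $s$-bit messages}, where $k,s\ge1$, uses a
public random string $r$. The players alternately send
$M_1,\dots,M_k\in\zo^s$, with Alice first. The recipient of $M_k$ then
announces an output in $\cO$. We treat the output as one more message $M_K$,
where $K=k+1$, and we put
\[
  s_1=\dots=s_k=s, \qquad s_K=\ell .
\]
Thus $M_j$ takes at most $2^{s_j}$ values. It equals
$f_j(u,r,M_1,\dots,M_{j-1})$, where $u$ is the speaker's input. We assume that
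$f_j$ is defined on all arguments, extending it arbitrarily if necessary.

\begin{definition}[Pseudodeterminism]
A protocol is \emph{pseudodeterministic with error $\delta$} if there is a
function $F$ such that, for every valid $(x,y)$, the value $F(x,y)$ is a
solution and $\Pr_r[M_K\ne F(x,y)]\le\delta$.
\end{definition}

The default error is $1/3$. Running a constant number of copies in parallel
and announcing the most frequent output lowers it to $1/100$. This multiplies
$s$ by a constant and adds no rounds.

\paragraph{Distributions.}
We write $\|\nu-\mu\|$ for total variation distance, so that
$1-\|\nu-\mu\|=\sum_x\min\{\nu(x),\mu(x)\}$. We write $\KL{\nu}{\mu}$ for
relative entropy. Pinsker's inequality implies
$\|\nu-\mu\|\le\sqrt{\KL{\nu}{\mu}/2}$. The next definition says what we mean
by a mild restriction.

\begin{definition}[Restrictions]
We write $\nu\preceq_d\mu$ if $\nu(x)\le2^d\mu(x)$ for all $x$.
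\end{definition}

\begin{fact}\label{fct:restrict}
If $\nu\preceq_d\mu$, then $\KL{\nu}{\mu}\le d$. If also $\mu\preceq_e\pi$,
then $\nu\preceq_{d+e}\pi$. If $\mu(A)\ge2^{-d}$, then the conditional
distribution $\mu|A$ satisfies $\mu|A\preceq_d\mu$.
\end{fact}

\section{Main Theorem: Multi-Round Lower Bound}\label{sec:main}

Throughout Sections~\ref{sec:basics} and~\ref{sec:elim}, we fix an arbitrary
search problem and a $k$-round pseudodeterministic protocol for it, with
$s$-bit messages and error $1/100$.

\subsection{Some Basics}\label{sec:basics}

A \emph{history} of length $j$ is a tuple $h=(r,m_1,\dots,m_j)$. A
\emph{rule} for round $j$ assigns to each history $h$ of length $j-1$ a
distribution on the possible values of $M_j$. Given a rule for each round, we
can generate a random history by drawing $r$ and then drawing the messages
one at a time.

A player with a random input follows rules of this kind. Let $X_h$ be the set
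of inputs $x$ such that $f_i(x,r,m_1,\dots,m_{i-1})=m_i$ for every odd
$i\le j$. For a distribution $\alpha$ on Alice's inputs, an odd $j$, and a
history $h$ of length $j-1$, let
\[
  \kappa^\alpha_j(m\mid h)=\alpha(X_{(h,m)})/\alpha(X_h).
\]
If the denominator is zero, we use the uniform distribution. Define $Y_h$ and
$\kappa^\beta_j$, for even $j$, in the same way for Bob.

The product of Alice's rules along a history $h$ telescopes to $\alpha(X_h)$,
and that of Bob's to $\beta(Y_h)$. If the protocol is run on
$(x,y)\sim\alpha\times\beta$, then $h$ has probability
$\Pr[r]\,\alpha(X_h)\beta(Y_h)$. Hence the distribution $P_{\alpha,\beta}$ of
the full history is generated by the rules $\kappa^\alpha$ and
$\kappa^\beta$. Likewise, if Alice has input $x\sim\alpha$ and Bob's messages
are drawn from arbitrary rules, then the history is generated by
$\kappa^\alpha$ and those rules. The same holds with the players exchanged.

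We shall replace the players, one round at a time, by rules that ignore the
inputs.

\begin{definition}[Scripts]
A \emph{script} is a sequence of rules $\sigma_1,\dots,\sigma_K$. Let $\nu$ be
a distribution on the inputs of the player who speaks in round $j$. In the
\emph{round-$j$ experiment for $\nu$}, this player draws an input from $\nu$
and follows the protocol through round $j$. The other player's messages are
drawn from the script. With $h$ denoting the history of length $j-1$ in this
experiment, put
\[
  H_j(\nu)=H(M_j\mid h), \qquad
  \err_j(\nu)=\E_h\,\KL{\kappa^\nu_j(\cdot\mid h)}{\sigma_j(\cdot\mid h)} .
\]
\end{definition}

The experiment, and hence $H_j$, depends only on
$\sigma_1,\dots,\sigma_{j-1}$. The quantity $\err_j$ depends also on
$\sigma_j$. Note that $0\le H_j(\nu)\le s_j$.

It is enough to compare each player with the script separately.

\begin{lemma}\label{lem:script}
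Let $T$ be the distribution of full histories generated by a script. Suppose
that $\err_j(\alpha)\le1/(100K)$ for all odd $j$ and
$\err_j(\beta)\le1/(100K)$ for all even $j$. Then
$\|P_{\alpha,\beta}-T\|\le1/10$.
\end{lemma}
\begin{proof}
Let $P_A$ be generated by $\kappa^\alpha$ in the odd rounds and by the script
in the even rounds. Let $P_B$ be generated by the script in the odd rounds
and by $\kappa^\beta$ in the even rounds. By the chain rule,
\[
  a:=\KL{P_A}{T}=\sum_{j\text{ odd}}\err_j(\alpha), \qquad
  b:=\KL{P_B}{T}=\sum_{j\text{ even}}\err_j(\beta),
\]
so $a+b\le1/100$. For every full history $h$, comparing factors gives
$P_{\alpha,\beta}(h)\,T(h)=P_A(h)\,P_B(h)$. When $T(h)>0$, put
$u=P_A(h)/T(h)$ and $v=P_B(h)/T(h)$. Then $P_{\alpha,\beta}(h)/T(h)=uv$, and
\[
  \min\{1,uv\}\ge\min\{1,u\}\min\{1,v\}\ge\min\{1,u\}+\min\{1,v\}-1 .
\]
Multiplying by $T(h)$ and summing over $h$, we obtain
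\[
  \|P_{\alpha,\beta}-T\|\le\|P_A-T\|+\|P_B-T\|
  \le\sqrt{a/2}+\sqrt{b/2}\le\sqrt{a+b}\le1/10 . \qedhere
\]
\end{proof}

\begin{definition}[Stability]
A pair of input distributions $(\alpha,\beta)$ is \emph{$d$-stable} if there
is a distribution $T$ such that $\|P_{\alpha',\beta'}-T\|\le1/10$ for all
$\alpha'\preceq_d\alpha$ and $\beta'\preceq_d\beta$.
\end{definition}

Our round elimination will end at a stable pair. The following lemma, which
is the only place where we use pseudodeterminism, describes what happens
there.

\begin{lemma}\label{lem:end}
Let $(\alpha,\beta)$ be $d$-stable, where $d\ge ks+\ell+1$. Suppose that, for
all $\alpha'\preceq_d\alpha$ and $\beta'\preceq_d\beta$, invalid inputs have
probability at most $1/100$ under $\alpha'\times\beta'$. Then there is a
single $o^*\in\cO$ such that, for all such $\alpha'$ and $\beta'$, the output
$o^*$ is a solution for some input in $\supp\alpha'\times\supp\beta'$.
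\end{lemma}
\begin{proof}
Say that a run \emph{fails} if its input is invalid or its output differs
from $F(x,y)$. Under each of the distributions $\alpha'\times\beta'$, a run
fails with probability at most $1/50$.

Choose a value $r_0$ of the coins for which the failure probability under
$\alpha\times\beta$ is at most $1/50$. With these coins, the messages
$M_1,\dots,M_K$ partition the inputs into at most $2^{ks+\ell}\le2^{d-1}$
rectangles. The rectangles of probability at least $2^{-d}$ have total
probability at least $1/2$. So one of them, say $X\times Y$, has conditional
failure probability at most $1/25$. Let $o^*$ be its output.

We have $\alpha|X\preceq_d\alpha$ and $\beta|Y\preceq_d\beta$. An input drawn
from $(\alpha|X)\times(\beta|Y)$ is valid and has $F(x,y)=o^*$ with
probability at least $24/25$. Now run the protocol on this input with
\emph{fresh} coins. It outputs $o^*$ with probability at least
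$0.96\cdot0.99>0.95$.

By stability, the protocol outputs $o^*$ with probability more than $0.75$
under every $\alpha'\times\beta'$. Since $0.75>1/50$, some run under
$\alpha'\times\beta'$ outputs $o^*$ and does not fail.
\end{proof}

\subsection{The Round Elimination Lemma}\label{sec:elim}

Suppose that $\sigma_1,\dots,\sigma_{j-1}$ have been chosen. Let $\pi$ be a
distribution on the inputs of the speaker of round $j$, and let $\lambda>0$.
For distributions $\nu$ with $\supp\nu\subseteq\supp\pi$, define
\begin{equation}\label{eq:phi}
  \Phi(\nu)=H_j(\nu)+\lambda\,\KL{\nu}{\pi} .
\end{equation}
The joint distribution of $(h,M_j)$ in the round-$j$ experiment is linear in
$\nu$. Thus $\Phi$ is continuous, and the minimum in the next lemma exists.

\begin{lemma}[Round Elimination]\label{lem:elim}
Let $A\subseteq\supp\pi$ be nonempty. Let $\mu$ minimize $\Phi$ among the
distributions supported within $A$, and set $\sigma_j=\kappa^\mu_j$. Then
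\begin{enumerate}
\item[(a)] $\mu\preceq_{\Phi(\mu)/\lambda}\pi$. If $A=\supp\pi$, then
  $\mu\preceq_{s_j/\lambda}\pi$.
\end{enumerate}
Moreover, every $\nu$ with $\supp\nu\subseteq\supp\mu$ satisfies
\begin{enumerate}
\item[(b)] $\err_j(\nu)\le\lambda\,\KL{\nu}{\mu}$;
\item[(c)] $\Phi(\nu)\le\Phi(\mu)+\lambda\,\KL{\nu}{\mu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in A$, let $c(x)\in[0,\infty]$ be the expectation of
$\log(1/\sigma_j(M_j\mid h))$ in the round-$j$ experiment in which the
speaker's input is $x$. If $x\in\supp\mu$, then every pair $(h,M_j)$ that can
occur with input $x$ has positive probability under $\mu$. So $c$ is finite
on $\supp\mu$.

Define a distribution $\gamma$ on $A$ by
\[
  \gamma(x)=\pi(x)\,2^{-c(x)/\lambda}/Z ,
\]
where $Z>0$ is the normalizing constant. Its support is the part of $A$ on
which $c$ is finite. Let $\nu$ be any distribution supported there. In the
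experiment for $\nu$, the conditional distribution of $M_j$ given $h$ is
$\kappa^\nu_j(\cdot\mid h)$, and therefore
$\E_\nu c=H_j(\nu)+\err_j(\nu)$. By the definition of $\gamma$, we also have
$\lambda\KL{\nu}{\gamma}=\lambda\KL{\nu}{\pi}+\E_\nu c+\lambda\log Z$.
Together these give
\begin{equation}\label{eq:gibbs}
  \Phi(\nu)=\lambda\,\KL{\nu}{\gamma}-\lambda\log Z-\err_j(\nu).
\end{equation}

Taking $\nu=\gamma$ shows that $\Phi(\gamma)\le-\lambda\log Z$. Taking
$\nu=\mu$, for which $\err_j(\mu)=0$, shows that
$\Phi(\mu)=\lambda\KL{\mu}{\gamma}-\lambda\log Z$. Since $\mu$ is a
minimizer, we must have $\mu=\gamma$ and $\Phi(\mu)=-\lambda\log Z$.

As $c\ge0$, it follows that $\mu(x)\le\pi(x)/Z=2^{\Phi(\mu)/\lambda}\pi(x)$.
If $A=\supp\pi$, then $\Phi(\mu)\le\Phi(\pi)\le s_j$. This proves~(a).
Equation~\eqref{eq:gibbs} now reads
\[
  \Phi(\nu)=\Phi(\mu)+\lambda\,\KL{\nu}{\mu}-\err_j(\nu).
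\]
Part~(b) follows from $\Phi(\nu)\ge\Phi(\mu)$, and part~(c) from
$\err_j(\nu)\ge0$.
\end{proof}

\begin{remark}
Suppose that $j=1$, that the message does not depend on the coins, and that
$\lambda\le1$. Let $q$ be the probability under $\pi$ of the most likely
message. Then every $\nu$ has
$\Phi(\nu)\ge\lambda\E_\nu\log(1/\Pr_\pi[M_1])\ge\lambda\log(1/q)$, and
equality holds when $\nu$ is $\pi$ conditioned on that message. This recovers
the step taken in~\cite{BC09}.
\end{remark}

\subsection{The Lower Bound}

We apply Lemma~\ref{lem:elim} once per round, with two precautions. Each
round must tolerate all the restrictions made after it, so the restrictions
have to shrink from round to round. Also, whenever we restrict one player, we
restrict the other in the same way. This prevents us from ever forcing a
coordinate to differ.

\begin{theorem}[Multi-Round Lower Bound]\label{thm:main}
If $\UR_n$ has a $k$-round pseudodeterministic protocol with $s$-bit
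messages, then
\[
  s=\Omega\left(\frac1k\Big(\frac{n}{\log^2n}\Big)^{1/(k+1)}\right),
\]
where the implied constant is absolute.
\end{theorem}
\begin{proof}
We may assume that the error is $1/100$ and that $n\ge14$. Set
\[
  \Delta_K=ks+\ell+1, \qquad
  \Delta_{j-1}=(1+100Ks_j)\,\Delta_j, \qquad
  \lambda_j=\frac1{100K\Delta_j} \qquad (1\le j\le K).
\]
We claim that $\Delta_0>n-7$. Suppose not.

Let $\mu_0$ be uniform on $\zo^n$. For $j=1,\dots,K$ in turn, apply
Lemma~\ref{lem:elim} to round $j$ with $\pi=\mu_{j-1}$, $A=\supp\pi$ and
$\lambda=\lambda_j$. This makes sense whoever speaks, since both players have
inputs in $\zo^n$. We obtain a rule $\sigma_j$ and a distribution $\mu_j$.
Since $s_j/\lambda_j=\Delta_{j-1}-\Delta_j$, part~(a) gives
\[
  \mu_j\preceq_{\Delta_{j-1}-\Delta_j}\mu_{j-1}.
\]

Consider any $\nu\preceq_{\Delta_K}\mu_K$. By Fact~\ref{fct:restrict}, we have
$\nu\preceq_{\Delta_j}\mu_j$ for every $0\le j\le K$. For $j\ge1$, part~(b)
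gives $\err_j(\nu)\le\lambda_j\Delta_j=1/(100K)$. By Lemma~\ref{lem:script},
the pair $(\mu_K,\mu_K)$ is therefore $\Delta_K$-stable. For $j=0$, we find
that $\nu$ gives each string probability at most
$2^{\Delta_0-n}\le2^{-7}$. Hence two independent strings drawn from such
distributions are equal with probability less than $1/100$.

Lemma~\ref{lem:end} now supplies an index $i^*$. Let $b$ be a most likely
value of coordinate $i^*$ under $\mu_K$, and let $\nu$ be $\mu_K$ conditioned
on this value. Then $\nu\preceq_1\mu_K$, so $i^*$ is a solution for some
input in $\supp\nu\times\supp\nu$. But every such input has
$x_{i^*}=y_{i^*}=b$. This contradiction proves the claim.

Since $s\ge1$ and $\ell=\log n\ge1$, we conclude that
\[
  n-7<(ks+\ell+1)(1+100Ks)^k(1+100K\ell)\le(101Ks)^{K}\cdot101K\log^2n .
\]
The theorem follows, because $(101K)^{1/K}<15$ for all $K\ge2$.
\end{proof}

\section{Upper Bounds and Data Streams}\label{sec:stream}

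In the streaming problem, a vector $v\in\mathbb{Z}^n$ starts at zero and
receives $\mathrm{poly}(n)$ updates, each adding $1$ or $-1$ to one
coordinate. Entries may be negative. The final vector is nonzero, and the
algorithm must output an index $i$ with $v_i\ne0$. The algorithm is
pseudodeterministic if every such stream has a correct output that is
returned with probability at least $2/3$. This output may depend on the order
of the updates.

The following upper bounds use a standard technique. We include them for
comparison.

\begin{theorem}\label{thm:upper}
Let $1\le k\le\log n$. Then $\UR_n$ has a $k$-round pseudodeterministic
protocol with $O(n^{1/k}\log n)$-bit messages. A nonzero coordinate can be
found pseudodeterministically in $k$ passes with $O(n^{1/k}\log n)$ bits of
space.
\end{theorem}
\begin{proof}
Let $q=\mathrm{poly}(n)$ be a prime larger than $3n^2$ and than the length of
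the stream. Pick $t\in\mathbb{F}_q$ at random, and let the \emph{fingerprint}
of an interval $J$ be $\sum_{i\in J}v_it^i \bmod q$. It is zero if $v$
vanishes on $J$. Otherwise it is zero with probability at most $n/q$.

Start with the interval $[n]$. In each pass, split the current interval into
at most $\lceil n^{1/k}\rceil$ nearly equal parts, compute their
fingerprints, and move to the first part whose fingerprint is nonzero. With
probability at least $1-kn/q\ge2/3$, this ends at the first nonzero
coordinate.

For $\UR_n$, take $v=x-y$. In each round, the speaker sends the current
interval and the fingerprints of its parts in the speaker's own string. By
linearity, the recipient can then choose the next interval.
\end{proof}

\begin{corollary}\label{cor:stream}
Every $p$-pass pseudodeterministic algorithm for finding a nonzero coordinate
uses
\[
  \Omega\left(\frac1p\Big(\frac{n}{\log^2n}\Big)^{1/(2p)}\right)
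\]
bits of space, even if its random bits are stored free of charge. Hence the
space complexity is $n^{\Theta(1/p)}$ for constant $p$, and the number of
passes needed for polylogarithmic space is $\Theta(\log n/\log\log n)$.
\end{corollary}
\begin{proof}
Alice lists an increment for each $i$ with $x_i=1$, in increasing order. Bob
follows with a decrement for each $i$ with $y_i=1$. The final vector is
$x-y$. The players simulate the algorithm by handing its memory back and
forth, using public coins for its random bits. This takes $2p-1$ messages,
and the canonical output on this stream serves as $F(x,y)$.
Theorem~\ref{thm:main} gives the space bound.

If the space is polylogarithmic and $p\le\log n$, that bound says
$n\le(\log n)^{O(p)}$, so $p=\Omega(\log n/\log\log n)$. Conversely,
Theorem~\ref{thm:upper} with $\lceil\log n/\log\log n\rceil$ passes gives
space $O(\log^2n)$.
\end{proof}

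The same calculation, applied to Theorems~\ref{thm:main}
and~\ref{thm:upper}, gives the last sentence of Theorem~\ref{thm:informal}.

\section{Total Search Problems}\label{sec:tfnp}

The proof of Theorem~\ref{thm:main} kept the two players' distributions
identical. It relied on the fact that inputs with $x=y$ have no solution. For
a total problem we need another way to avoid forcing a solution, and we take
it from a decision tree adversary.

Let $\varphi$ be an unsatisfiable CNF formula in $N\ge256$ variables. Suppose
that it has $2^\ell\ge2$ clauses, each of width at most $w$. Let
$\dt(\varphi)$ be the least depth of a deterministic decision tree that,
given an assignment, finds a falsified clause.

\begin{definition}[Lifted search problem]
Let $m=N^8$. In $\Search_\varphi$, Alice has $x\in[m]^N$ and Bob has
$y\in\zo^{N\times m}$. Together they define an assignment $z(x,y)$ by
$z_i=y_{i,x_i}$. A solution is a clause of $\varphi$ that $z(x,y)$ falsifies.
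\end{definition}

Every input is valid, and a solution can be checked with $O(w\log N)$ bits.

\begin{theorem}[Bounded-Round Lifting]\label{thm:lift}
If $\Search_\varphi$ has a $k$-round pseudodeterministic protocol with
$s$-bit messages and error $1/100$, then, with $K=k+1$,
\[
  \dt(\varphi)\le(ks+\ell+w\log m+1)\,(1+303K^2s)^k\,(1+303K^2\ell).
\]
\end{theorem}

A distribution $\alpha$ on $[m]^N$ is \emph{$\theta$-dense} on
$J\subseteq[N]$ if $\Pr_{x\sim\alpha}[x_I=a]\le m^{-\theta|I|}$ for all
$I\subseteq J$ and $a\in[m]^I$. Given $J$ and a distribution $\beta$ on Bob's
inputs, call $x$ \emph{good} if
\begin{equation}\label{eq:good}
  \Pr_{y\sim\beta}[z(x,y)_I=b]\ge2^{-|I|-1}
  \qquad\text{for all } I\subseteq J \text{ and } b\in\zo^I .
\end{equation}
The next lemma is a version of the uniformity lemmas of~\cite{GPW17}. We
prove it in the appendix.

\begin{lemma}\label{lem:good}
Suppose that $\alpha$ is $\frac12$-dense on $J$, and that $\beta\preceq_N U$,
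where $U$ is uniform. Then $x\sim\alpha$ is good with probability at least
$1/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Set $\Delta_K=ks+\ell+w\log m+1$, and
\[
  \Delta_{j-1}=(1+303K^2s_j)\,\Delta_j, \qquad
  \lambda_j=\frac1{100K\Delta_j}, \qquad
  \theta_j=1-\frac j{2K}.
\]
We must show that $\dt(\varphi)\le\Delta_0$. Suppose not. Then
$\Delta_0<N$.

For a partial assignment $\rho$ to $|\rho|$ variables, let
$\dt(\varphi|\rho)$ be the depth needed on assignments that extend $\rho$.
Call $\rho$ \emph{safe} if $\dt(\varphi|\rho)>\Delta_0-|\rho|$. The empty
assignment is safe. One query lowers the required depth by at most one for
some answer, so a safe assignment extends to a safe assignment on any given
set of further variables. A safe $\rho$ with $|\rho|\le\Delta_0$ falsifies no
clause.

We construct partial assignments $\rho_j$, distributions $\alpha_j$ and
$\beta_j$, and rules $\sigma_j$. Write $J_j$ for the set of variables not
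assigned by $\rho_j$. We start with $\rho_0$ empty and $\alpha_0,\beta_0$
uniform, and we maintain the following properties, the last two for $j\ge1$.
\begin{enumerate}
\item[(i)] $\rho_j$ is safe, $|\rho_j|\le\Delta_0-\Delta_j$, and $z(x,y)$
  extends $\rho_j$ for all $(x,y)\in\supp\alpha_j\times\supp\beta_j$.
\item[(ii)] $\alpha_j$ is $\theta_j$-dense on $J_j$.
\item[(iii)] $\alpha_j\preceq_{\Delta_{j-1}-\Delta_j}\alpha_{j-1}$ and
  $\beta_j\preceq_{\Delta_{j-1}-\Delta_j}\beta_{j-1}$.
\item[(iv)] $\err_j(\nu)\le1/(100K)$ for all $\nu\preceq_{\Delta_j}\alpha_j$
  if $j$ is odd, and for all $\nu\preceq_{\Delta_j}\beta_j$ if $j$ is even.
\end{enumerate}
Since $\theta_j\ge1/2$ and $\Delta_0<N$, properties~(ii) and~(iii) ensure
that Lemma~\ref{lem:good} applies to $(\alpha_j,\beta_j,J_j)$ for every $j$.

\emph{Bob's rounds.} For even $j$, apply Lemma~\ref{lem:elim} with
$\pi=\beta_{j-1}$, $A=\supp\pi$ and $\lambda=\lambda_j$, to obtain $\beta_j$
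and $\sigma_j$. Keep $\alpha_j=\alpha_{j-1}$ and $\rho_j=\rho_{j-1}$. All four
properties hold, because $s_j/\lambda_j\le\Delta_{j-1}-\Delta_j$ and
$\lambda_j\Delta_j=1/(100K)$.

\emph{Alice's rounds.} For odd $j$, define $\Phi$ by~\eqref{eq:phi} with
$\pi=\alpha_{j-1}$ and $\lambda=\lambda_j$. Let $G$ be the set of good
$x\in\supp\alpha_{j-1}$, with respect to $\beta_{j-1}$ and $J_{j-1}$. Consider
all triples $(I,a,\nu)$ such that $I\subseteq J_{j-1}$, $a\in[m]^I$, and $\nu$
is supported within $\{x\in G:x_I=a\}$. Choose one, $(I,a,\alpha_j)$, that
minimizes
\[
  \Psi(I,\nu)=\Phi(\nu)/\lambda_j-\theta_j|I|\log m .
\]
In particular, $\alpha_j$ minimizes $\Phi$ on $A=\{x\in G:x_I=a\}$. So
Lemma~\ref{lem:elim} applies with $\sigma_j=\kappa^{\alpha_j}_j$, and part~(b)
gives property~(iv).

Put $u=s_j/\lambda_j+1$. Then $u\le101Ks_j\Delta_j$, so
$3Ku\le\Delta_{j-1}-\Delta_j$. Since $\alpha_{j-1}(G)\ge1/2$, we have
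\[
  \Psi(I,\alpha_j)\le\Psi(\emptyset,\alpha_{j-1}|G)\le u .
\]
On the other hand, $\alpha_j$ is supported on an event of probability at most
$m^{-\theta_{j-1}|I|}$ under $\alpha_{j-1}$. Hence
\[
  \Phi(\alpha_j)/\lambda_j\ge\KL{\alpha_j}{\alpha_{j-1}}
  \ge\theta_{j-1}|I|\log m .
\]
As $\theta_{j-1}-\theta_j=1/(2K)$, these two bounds give
\begin{equation}\label{eq:small}
  |I|\log m\le2Ku
  \qquad\text{and}\qquad
  \Phi(\alpha_j)/\lambda_j\le u+|I|\log m\le3Ku .
\end{equation}
Part~(a) of Lemma~\ref{lem:elim} now gives the first half of~(iii).

Extend $\rho_{j-1}$ to a safe assignment $\rho_j$ by assigning the variables
in $I$. Let $\beta_j$ be $\beta_{j-1}$ conditioned on $y_{i,a_i}=\rho_j(i)$
for all $i\in I$. Some good $x$ has $x_I=a$, so by~\eqref{eq:good} this event
has probability at least $2^{-|I|-1}$. By~\eqref{eq:small}, we have
$|I|+1\le3Ku$. This gives~(i) and the second half of~(iii).

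For~(ii), let $I'\subseteq J_j$, and suppose that the event $x_{I'}=a'$ has
probability $q>0$ under $\alpha_j$. Let $\nu$ be $\alpha_j$ conditioned on
this event. Then $(I\cup I',(a,a'),\nu)$ is one of our triples. By minimality
and part~(c) of Lemma~\ref{lem:elim},
\[
  0\le\Psi(I\cup I',\nu)-\Psi(I,\alpha_j)\le\log(1/q)-\theta_j|I'|\log m .
\]
So $q\le m^{-\theta_j|I'|}$, as required.

\emph{The contradiction.} By~(iii), (iv) and Lemma~\ref{lem:script}, the pair
$(\alpha_K,\beta_K)$ is $\Delta_K$-stable. Let $C^*$ be the clause supplied by
Lemma~\ref{lem:end}, and let $I$ be the set of its variables that lie in
$J_K$. By Lemma~\ref{lem:good}, there is an $a\in[m]^I$ such that the event
``$x$ is good and $x_I=a$'' has probability at least $m^{-w}/2$ under
$\alpha_K$. Let $\alpha'$ be $\alpha_K$ conditioned on this event.

Extend $\rho_K$ to a safe assignment $\rho'$ by assigning the variables in
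$I$. Let $\beta'$ be $\beta_K$ conditioned on $y_{i,a_i}=\rho'(i)$ for all
$i\in I$. By~\eqref{eq:good}, this event has probability at least $2^{-w-1}$.
Thus $\alpha'\preceq_{\Delta_K}\alpha_K$ and $\beta'\preceq_{\Delta_K}\beta_K$.

Since $|\rho'|\le\Delta_0-\Delta_K+w\le\Delta_0$, the assignment $\rho'$ does
not falsify $C^*$. It assigns every variable of $C^*$, so it satisfies $C^*$.
But $z(x,y)$ extends $\rho'$ throughout $\supp\alpha'\times\supp\beta'$. Hence
$C^*$ is a solution for none of these inputs, contrary to
Lemma~\ref{lem:end}.
\end{proof}

As in~\cite{GIPS21}, we now take a random formula.

\begin{fact}\label{fct:cnf}
For all large $N$, there is a $3$-CNF $\varphi$ with $N$ variables and $O(N)$
clauses such that every assignment falsifies at least a tenth of the clauses,
and $\dt(\varphi)=\Omega(N)$.
\end{fact}

Indeed, choose $CN$ random clauses for a large constant $C$. Each assignment
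falsifies an eighth of them in expectation, so the first property holds with
high probability by Chernoff and union bounds. A decision tree of depth $t$
yields a resolution refutation of width at most $t$. For constant $C$, a
random $3$-CNF with high probability requires refutation width
$\Omega(N)$~\cite{BW01}.

\begin{corollary}[Conjecture~\ref{conj:tfnp} for Constant Rounds]\label{cor:tfnp}
There is a $\mathsf{TFNP}$ communication problem with inputs of at most $n$
bits and a one-round randomized protocol of cost $O(\log n)$, for which every
$k$-round pseudodeterministic protocol needs messages of
\[
  \Omega\left(\frac1{k^2}\Big(\frac{n^{1/9}}{\log^2n}\Big)^{1/(k+1)}\right)
\]
bits. This is $n^{\Omega(1)}$ for every constant $k$, and it is
superpolylogarithmic whenever $k=o(\log n/\log\log n)$.
\end{corollary}
\begin{proof}
Take $\Search_\varphi$ for the formula of Fact~\ref{fct:cnf}, so that
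$n=Nm=N^9$. In the randomized protocol, the public coins select $30$ clauses
independently and uniformly. Alice sends $x_i$ for each variable $i$ that
occurs in them. Bob then finds a falsified clause with probability at least
$1-0.9^{30}>2/3$.

For the lower bound, reduce the error to $1/100$ and apply
Theorem~\ref{thm:lift} with $w=3$ and $\ell=O(\log N)$. This gives
$N\le(304K^2s)^K\cdot O(K^2\log^2N)$, and the bound follows.
\end{proof}

\section{Concluding Remarks}

We have shown that rounds of a pseudodeterministic protocol can be eliminated
without fixing its coins. This determines the round complexity of the
universal relation at polylogarithmic cost, and the pass complexity of
finding a nonzero coordinate in polylogarithmic space, up to constant
factors.

Several gaps remain. For $\UR_n$ the exponent lies between $1/(k+1)$ and
$1/k$, and for $k=1$ the bound of~\cite{GGMW20} is stronger than ours. For
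streams, the exponent lies between $1/(2p)$ and $1/p$. Our reduction creates
negative entries, so it does not cover strict turnstile streams. It also does
not treat the problem of finding a duplicate, or norm estimation, both
studied in~\cite{GGMW20}.

The main open problem is Conjecture~\ref{conj:tfnp} without a limit on
rounds. Our argument loses a factor of at least $s$ in each round. By
Theorem~\ref{thm:upper}, a loss of this kind is unavoidable in any argument
that also applies to the universal relation. A proof of the full conjecture
must therefore use more about the problem than ours does.

\appendix

\section{Proof of the Uniformity Lemma}

We use the following form of the hypercontractive
inequality~\cite[Chapter~9]{OD14}. For a real function $f$ on the Boolean
cube and $1\le p\le2$,
\[
  \sum_S(p-1)^{|S|}\,\widehat f(S)^2\le\|f\|_p^2 ,
\]
where the norm and the Fourier coefficients refer to the uniform
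distribution.

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Let $f=\beta/U$, so that $\E_U f=1$ and $0\le f\le2^N$. Take $p=1+1/N$. Then
$\|f\|_p^p\le(2^N)^{p-1}=2$, and hence
\begin{equation}\label{eq:level}
  \sum_S N^{-|S|}\,\widehat f(S)^2\le4 .
\end{equation}

For $I\subseteq J$ and $a\in[m]^I$, let $S(I,a)=\{(i,a_i):i\in I\}$. This is a
set of $|I|$ of Bob's coordinates, and different values of $a$ give different
sets. By Fourier inversion, for every $x$ and every $b\in\zo^J$,
\[
  \Pr_{y\sim\beta}[z(x,y)_J=b]
  =2^{-|J|}\sum_{I\subseteq J}(-1)^{\sum_{i\in I}b_i}\,\widehat f(S(I,x_I))
  \ge2^{-|J|}\,(1-\eta(x)),
\]
where $\eta(x)=\sum_{\emptyset\ne I\subseteq J}|\widehat f(S(I,x_I))|$. If
$\eta(x)\le1/2$, then summing this bound over the coordinates outside any
given subset of $J$ yields~\eqref{eq:good}. So such an $x$ is good.

Fix a nonempty $I\subseteq J$. By the Cauchy--Schwarz inequality, the density
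of $\alpha$, inequality~\eqref{eq:level}, and $m=N^8$,
\[
  \E_{x\sim\alpha}|\widehat f(S(I,x_I))|
  \le\Big(m^{-|I|/2}\sum_{a}\widehat f(S(I,a))^2\Big)^{1/2}
  \le\big(4N^{-4|I|}N^{|I|}\big)^{1/2}=2N^{-3|I|/2}.
\]
Summing over $I$ and using $N\ge256$, we get
\[
  \E_{x\sim\alpha}\eta(x)\le2\big((1+N^{-3/2})^N-1\big)
  \le2\big(e^{1/\sqrt N}-1\big)\le\frac4{\sqrt N}\le\frac14 .
\]
By Markov's inequality, $\eta(x)\le1/2$ with probability at least $1/2$.
\end{proof}

\end{document}
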